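\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\def\d{\partial}\def\vr{\varrho}\def\T{\mathbb T^3}
\def\bS{\mathbb S}\def\bA{\mathbb A}\def\one{\mathbf 1}
\def\cE{\mathcal E}\def\cG{\mathcal G}\def\cH{\mathcal H}
\def\cD{\mathcal D}\def\cQ{\mathcal Q}\def\cB{\mathcal B}
\def\bV{\mathbf V}\def\bv{\mathbf v}\def\bz{\mathbf z}\def\bw{\mathbf w}
\def\bF{\mathbf F}\def\bG{\mathbf G}\def\bg{\mathbf g}\def\by{\mathbf y}
\def\ue{u_{\rm eff}}

\begin{document}
\title[Full compressible MHD system]{Eventual regularity and exponential decay of large weak solutions to the full compressible magnetohydrodynamic system}
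\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{76W05, 35Q35, 35B65, 35B40}
\keywords{Full compressible MHD system; Navier--Stokes--Fourier system; Weak solutions; Eventual regularity; Entropy production}

\begin{abstract}
We study the viscous, resistive and heat-conducting compressible MHD system on the three-dimensional torus, in the weak formulation of Ducomet, Feireisl and Novotn\'y. The transport coefficients depend on the temperature, the data may be arbitrarily large and contain vacuum, and the entropy balance is only an inequality. We prove that every weak solution converges exponentially fast to equilibrium and becomes regular after a finite time. From that time on, the density is bounded, the temperature is bounded above and below, the velocity is bounded in $W^{1,6}$, the temperature and the magnetic field are bounded in $H^2$, and the entropy inequality is an equality. The Navier--Stokes--Fourier system is a special case. The main step is a regularity theorem whose only smallness assumption is on the relative energy.
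\end{abstract}
\maketitle

\section{Introduction}
A viscous gas that conducts heat and electricity is governed by
\begin{equation}\label{mhd}
\left\{\begin{aligned}
&\d_t\vr+\div(\vr u)=0,\\
&\d_t(\vr u)+\div(\vr u\otimes u)+\nabla p=\div\bS(\theta,\nabla u)+\curl B\times B,\\
&\d_t(\vr s)+\div(\vr su)-\div\big(\kappa(\theta)\nabla\theta/\theta\big)=\sigma,\\
&\d_tB+\curl(\nu(\theta)\curl B)=\curl(u\times B),\qquad\div B=0.
\end{aligned}\right.
\end{equation}
We take $t>0$ and $x\in\T=\mathbb R^3/\mathbb Z^3$. The unknowns are the density $\vr$, the velocity $u$, the temperature $\theta$ and the magnetic field $B$. The viscous stress and the entropy production are
\begin{gather*}
\bS(\theta,\nabla u)=\mu(\theta)\big(\nabla u+\nabla u^T-\tfrac23\div u\,{\rm Id}\big)+\eta(\theta)\div u\,{\rm Id},\\
\sigma=\theta^{-1}\big(\bS(\theta,\nabla u):\nabla u+\nu(\theta)|\curl B|^2+\kappa(\theta)|\nabla\theta|^2/\theta\big).
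\end{gather*}
As in \cite{DF,FN1}, the pressure, internal energy and entropy are those of a monatomic gas with radiation. With $a>0$ and $\xi=\vr\theta^{-3/2}$,
\[
p=\theta^{5/2}P(\xi)+\tfrac a3\theta^4,\qquad \vr e=\tfrac32\theta^{5/2}P(\xi)+a\theta^4,\qquad \vr s=\vr S(\xi)+\tfrac{4a}3\theta^3,
\]
where $S'=-\frac32\Gamma/\xi^2$ and $\Gamma\triangleq\frac53P-\xi P'$. We assume that $P,\Gamma\in C^1([0,\infty))$, that $\mu,\eta,\nu,\kappa$ are smooth on $(0,\infty)$, and that
\begin{equation}\label{hyp}
\begin{gathered}
P(0)=0,\quad P'>0,\quad \Gamma>0\ \text{for }\xi>0,\quad |\Gamma'|\le C,\quad \lim_{\xi\to\infty}\xi^{-5/3}P(\xi)=p_\infty>0,\\
\mu\approx\nu\approx1+\theta,\qquad 0\le\eta\lesssim1+\theta,\qquad\kappa\approx1+\theta^3.
\end{gathered}
\end{equation}
The condition on $\Gamma'$ is a differentiated form of the usual hypothesis $\Gamma\le C\xi$. An example is $p=\vr^{5/3}+\vr\theta+\frac a3\theta^4$.

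Near a constant state the large-time behavior is well understood. Umeda, Kawashima and Shizuta \cite{UKS} identified the dissipative structure of the linearized equations, and Kawashima \cite{K} proved global existence and decay of small smooth solutions. For the barotropic system in the whole space, Shi and Xu \cite{SX} obtained decay rates for data that are small in critical $L^p$ Besov spaces; see also \cite{BWY}. Solutions with small energy and bounded, possibly discontinuous density were constructed by Hoff \cite{H} and Huang and Li \cite{HL} for heat-conducting fluids, and by Suen and Hoff \cite{SH} for barotropic MHD. These three works assume constant viscosities, and their estimates concern the particular solutions constructed there.

For large data, global solutions are known only in a weak sense. They were built by Lions \cite{Li} and Feireisl \cite{F} for compressible fluids, by Hu and Wang \cite{HW} for barotropic MHD, by Feireisl and Novotn\'y \cite{FN1} for the Navier--Stokes--Fourier system, and by Ducomet and Feireisl \cite{DF} for the full MHD system. Convergence to equilibrium without a rate is discussed in \cite{FP,HW}. Rates for large barotropic solutions have been obtained under an a priori upper bound on the density, see \cite{PSW,LWZ}.

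It is natural to ask whether the small-data picture describes the fate of \emph{every} solution. For homogeneous incompressible fluids it does: Leray \cite{Le} showed that his weak solutions are smooth after a finite time. He chose a time at which the solution is small in a critical norm and applied weak--strong uniqueness. This argument is unavailable for \eqref{mhd}. The density gains no derivatives, it is not even known to be square integrable, and the weak--strong uniqueness theorem of \cite{FN2} requires a regular reference density. There is also no equation for the temperature, since a weak solution may produce more entropy than $\sigma$. We prove the analogue of Leray's theorem by a different route.

\begin{defn}\label{def}
A weak solution of \eqref{mhd} on $(0,\infty)\times\T$ consists of $\vr\ge0$, $u$, $\theta>0$ and $B$ with
\[
\vr^{5/3},\ \vr|u|^2,\ \theta^4,\ |B|^2,\ \vr s\in L^\infty(0,\infty;L^1),\qquad u,\ B,\ \log\theta,\ \theta^{3/2}\in L^2_{loc}(H^1),
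\]
and $\sigma\in L^1_{loc}(L^1)$, such that:
\begin{itemize}
\item \eqref{mhd} holds in distributions, with $\ge$ in place of $=$ in the third line;
\item $\d_t\varphi(\vr)+\div(\varphi(\vr)u)=(\varphi(\vr)-\vr\varphi'(\vr))\div u$ whenever $\varphi\in C^1([0,\infty))$ is constant for large arguments;
\item the total energy $\int(\frac12\vr|u|^2+\vr e+\frac12|B|^2)\,dx$ equals a constant $E_0$ for almost every $t$.
\end{itemize}
\end{defn}
This is the periodic form of the notion used in \cite{DF,FN1}. The existence theorems there are written for insulated containers; no existence result is used below.

The integrals of $\vr$, $\vr u$ and $B$ are conserved. We suppose that the mass is positive. After a Galilean transformation and a change of units, $\int\vr=1$ and $\int\vr u=0$. The vector $I\triangleq\int B$ is arbitrary. We have $\vr e>\frac32p_\infty\vr^{5/3}$, and $e(1,\cdot)$ increases from $\frac32p_\infty$ to infinity. Hence there is a unique $\bar\theta>0$ with $e(1,\bar\theta)+\frac12|I|^2=E_0$. We choose the unit of temperature so that $\bar\theta=1$. These changes preserve \eqref{hyp}.

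Let $\Psi\triangleq\vr e-\theta\vr s$ be the free energy, and put
\begin{align*}
\Phi(\vr,\theta|\Theta)&\triangleq(\vr e)(\vr,\theta)-\Theta\,(\vr s)(\vr,\theta)-\Psi(\vr,\Theta),\\
Q(\vr)&\triangleq\Psi(\vr,1)-\Psi(1,1)-\Psi_\vr(1,1)(\vr-1).
\end{align*}
Both functions are nonnegative. The relative energy is
\[
\cE(t)\triangleq\int\Big(\tfrac12\vr|u|^2+\tfrac12|B-I|^2+\Phi(\vr,\theta|1)+Q(\vr)\Big)dx.
\]
It equals a constant minus $\int\vr s$, so it is essentially nonincreasing. We write $\cE_0$ for its essential supremum. Finally we introduce the material derivative and the effective velocity:
\[
D\triangleq\d_t+u\cdot\nabla,\qquad \ue\triangleq u-\nabla\Delta^{-1}q(\vr,\theta),\qquad q\triangleq\frac{p}{\frac43\mu+\eta}.
\]
Here $\Delta^{-1}$ acts on the mean-free part. Our main result is the following.

\begin{thm}\label{main}
Assume \eqref{hyp}, and let $(\vr,u,\theta,B)$ be any weak solution, normalized as above. There are positive constants $c,C,T_*$, depending only on the constitutive functions, $I$ and $\cE_0$, such that
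\begin{equation}\label{exp}
\cE(t)\le Ce^{-ct}\qquad\text{for a.e. }t>0,
\end{equation}
and such that, for a.e. $t>T_*$,
\begin{equation}\label{reg}
\begin{gathered}
0\le\vr\le C,\qquad\tfrac12\le\theta\le2,\\
\|u\|_{W^{1,6}}+\|(\ue,\theta,B)\|_{H^2}+\|(\sqrt\vr Du,D\theta,DB)\|_{L^2}\le C,\\
\int_t^{t+1}\big(\|(\ue,\theta,B)\|_{W^{2,4}}^2+\|D(u,\theta,B)\|_{H^1}^2\big)\,dt'\le C.
\end{gathered}
\end{equation}
Moreover, the entropy balance in \eqref{mhd} holds with equality on $(T_*,\infty)\times\T$.
\end{thm}

The core of the paper is a regularity theorem at the level of the energy, which is supercritical.

\begin{thm}\label{eps}
For each $T>0$ there is $\varepsilon_0>0$, depending only on $T$, $I$ and the constitutive functions, with the following property. If a weak solution satisfies $\cE\le\varepsilon_0$ a.e. on $(t_*,\infty)$, then \eqref{reg} and the entropy equality hold on $(t_*+T,\infty)$. The constant $C$ has the same dependence as $\varepsilon_0$.
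\end{thm}

\begin{rem}
Taking $B\equiv0$ gives both theorems for the Navier--Stokes--Fourier system. For these heat-conducting systems we know of no earlier unconditional result giving eventual regularity, a pointwise lower bound on the temperature, or the disappearance of the entropy defect.
\end{rem}

\begin{rem}
Continuity or strict positivity of the density should not be expected, because jumps and vacuum are carried along by the flow (see \cite{H,HL}). We claim no regularity before $T_*$, and we do not treat walls or the whole space.
\end{rem}

\begin{cor}\label{cor}
Every weak solution satisfies, for a.e. $t>T_*$,
\[
\|(u,\theta-1,B-I)\|_{W^{1,4}}+\|\vr-1\|_{L^4}+\|(\vr-1)_+\|_{L^\infty}\le Ce^{-ct}.
\]
In particular $u$, $\theta$ and $B$ converge uniformly.
\end{cor}

Let us explain the proof of Theorem \ref{eps}. Higher-order estimates cannot be performed on a weak solution. We therefore keep its density, cut it off at a height $K$, and solve a finite-dimensional system for a comparison velocity, temperature and magnetic field, with frequencies up to $N=K^{40}$. The comparison fields obey estimates that are uniform in $K$. A relative energy inequality shows that they stay within $O(N^{-1})$ of the weak solution. It also damps the energy stored above the height $K$, at the rate $K^{5/3}$. This gain lets us restart, after a time $1/K$, with $2K$ in place of $K$. The waiting times are summable, and in the limit the comparison fields coincide with the solution.

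The thermal pressure is an obstacle to this scheme. Truncating it requires an $L^\infty$ bound on the material derivative of the comparison temperature, while leaving it untruncated requires $\vr\in L^2$. We have neither. We resolve this by evaluating the energy of the density level $\ell$ at a temperature smoothed at frequency $\ell$; see \eqref{excess}.

Several ingredients are borrowed. Estimates on material derivatives and the effective flux are due to Hoff \cite{H}, and the effective velocity to Haspot \cite{Ha}; it is also used in \cite{SX}. The relative energy adapts that of Feireisl and Novotn\'y \cite{FN2}. The pressure test in Section 4 goes back to Lions \cite{Li}, and the iteration over heights is in the spirit of De Giorgi. Related regularity questions for two-dimensional inhomogeneous incompressible flows are treated in \cite{CDSV,S}.

Section 2 collects the tools. Section 3 proves Theorem \ref{eps}, and Section 4 proves Theorem \ref{main} and Corollary \ref{cor}.

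\section{Preliminary}
We write $\|\cdot\|_j$ for the $L^j(\T)$ norm and $\langle f\rangle=\int f$. The notation $f\lesssim g$ means $f\le Cg$, and $f\approx g$ means $f\lesssim g\lesssim f$.

Let $c_v\triangleq\d_\theta(\vr e)$. Direct computation gives $\Psi_\theta=-\vr s$, $\vr\Psi_\vr-\Psi=p$, $\Psi_{\vr\vr}=p_\vr/\vr$ and
\[
c_v=\theta\,\d_\theta(\vr s)=\tfrac94\theta^{3/2}\Gamma(\xi)+4a\theta^3,\qquad p_\theta=\tfrac32\theta^{3/2}\Gamma(\xi)+\tfrac{4a}3\theta^3.
\]
By \eqref{hyp},
\begin{equation}\label{th}
0\le\theta^{3/2}\Gamma\lesssim\vr,\quad p_\vr\approx\theta+\vr^{2/3},\quad|\d_\vr(c_v,p_\theta)|\lesssim1,\quad|\d_\theta(c_v,p_\theta)|\lesssim1+\vr,
\end{equation}
where the last bound is locally uniform in $\theta>0$. Hence $Q\approx(\vr-1)^2(1+\vr)^{-1/3}$. Since $\Phi=\int_\Theta^\theta(1-\Theta/y)c_v(\vr,y)\,dy$, we have for $\frac12\le\Theta\le2$
\begin{equation}\label{Phi}
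|\theta-\Theta|^2+|\theta-\Theta|^4\lesssim\Phi\lesssim(1+\vr)|\theta-\Theta|^2+|\theta-\Theta|^4+\vr|\log\theta|\one_{\theta<1/4}.
\end{equation}

For rough $f$, the expression $Df$ means $\d_tf+\div(fu)-f\div u$. The next statement is a consequence of the commutator lemma of DiPerna and Lions.

\begin{prop}[\cite{DL}]\label{chain}
Let $u\in L^2(H^1)$, and let $f\in L^\infty(L^2)$ be vector valued with $Df\in L^1(L^1)$. Then $D\varphi(f)=\nabla\varphi(f)\cdot Df$ for every $C^1$ function $\varphi$ with bounded gradient. If $f\in L^\infty(L^j)$ for all $j<\infty$ and $Df\in L^2(L^{j_0})$ for some $j_0>1$, then $\nabla\varphi$ may grow polynomially.
\end{prop}

A renormalized density is continuous in time with values in $L^1$ (see \cite[Chap.~4]{F}). Approximating $\min(\cdot,\ell)$ by $C^1$ functions gives
\begin{equation}\label{ren}
\begin{gathered}
D\min(\vr,\ell)=-\vr\one_{\vr\le\ell}\div u,\\
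\d_t(\vr-\ell)_++\div((\vr-\ell)_+u)=-\ell\one_{\vr>\ell}\div u.
\end{gathered}
\end{equation}
The chain rule also applies to $\Psi$ and $\vr s$, which behave like $\vr\log\vr$ at vacuum: shift the density by a positive constant and use dominated convergence.

Let $\cG$ be a set of times of full measure, consisting of Lebesgue points of $t\mapsto(\vr u,\vr s,B)\in L^1$ at which all the almost-everywhere properties of the solution hold. The weak formulations can be integrated between any two times of $\cG$. By mollification, a field $v$ with
\begin{equation}\label{test}
v\in L^\infty(W^{1,j})\ \text{for all }j<\infty,\qquad\div v\in L^\infty(L^\infty),\qquad\d_tv\in L^2(L^6)
\end{equation}
is an admissible test function in the momentum equation, and $|v|^2$ is admissible in the mass equation.

Let $\mathcal P_N$ be the space of real trigonometric polynomials of degree at most $N$ in each variable, and $\Pi_N$ the orthogonal projection onto it. The following facts are the classical theorems of M.~Riesz, Jackson and Bernstein.

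\begin{prop}\label{fourier}
For $1<j<\infty$ and $j\le j'\le\infty$, uniformly in $N\ge1$,
\begin{gather*}
\|\Pi_Nf\|_j\lesssim\|f\|_j,\qquad\|f-\Pi_Nf\|_j\lesssim N^{-1}\|\nabla f\|_j,\\
\|f\|_{j'}\lesssim N^{3/j-3/j'}\|f\|_j\quad\text{if }f\in\mathcal P_N.
\end{gather*}
\end{prop}

\begin{prop}\label{poinc}
For every $\alpha>0$ there is $C_\alpha$ such that, if the measure of $\cB\subset\T$ is small enough in terms of $\alpha$, then
\[
\|f\|_5\le\alpha\|\nabla f\|_2+C_\alpha\|f\|_{L^2(\T\setminus\cB)}.
\]
\end{prop}
\begin{proof}
H\"older's inequality gives $\|f\|_5\le\|f\|_{L^2(\T\setminus\cB)}^{1/10}\|f\|_6^{9/10}+|\cB|^{1/30}\|f\|_6$. Use $\|f\|_6\lesssim\|\nabla f\|_2+\|f\|_5$ and Young's inequality.
\end{proof}

\section{The proof of the regularity theorem}
By translation in time, it suffices to suppose that $T$ is small, that $\cE\le\varepsilon_0\le1$ on $(0,T)$, and to prove the assertions on $(3T/4,T)$. Then $\|\vr\|_{5/3}+\|\theta\|_4\lesssim1$. The set $\cB=\{\vr<\frac12\}\cup\{\theta<\frac12\}$ has measure $O(\varepsilon_0)$, and Proposition \ref{poinc} is always applied with this set. In the first four steps, constants do not depend on $T$, $\varepsilon_0$ or the height $K$. We take $K$ large and $\varepsilon_0$ small in terms of these constants.

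\subsection{First step: The comparison system}
Let $K$ be a power of $2$, and set
\[
N=K^{40},\qquad\Pi=\Pi_N,\qquad r=\min(\vr,K),\qquad\vr^\sharp=\vr\one_{\vr>K}.
\]
We call the density \emph{$K$-tame} at a given time if
\begin{equation}\label{tame}
\int_{\vr>\ell}\vr^{5/3}\,dx\le\ell^{5/3-80}\qquad\text{for }\ell=2,4,8,\dots,K.
\end{equation}
In that case $|\{\vr>\ell\}|\le\ell^{-80}$ for these $\ell$, and therefore
\begin{equation}\label{tail}
\|\min(\vr,2K)\|_{60}\lesssim1,\qquad|\{\vr>K\}|\le N^{-2},\qquad\|\vr^\sharp\|_{5/3}\le KN^{-6/5}\le N^{-1}.
\end{equation}

A \emph{state of height $K$} is a vector $\bV=(V,\Theta,b)\in\mathcal P_N^3\times\mathcal P_N\times\mathcal P_N^3$ with $\|\bV-\bar\bV\|_\infty\le\delta$. Here $\bar\bV=(0,1,I)$, and $\delta$ is a small constant fixed below. Subscripts $1,2,3$ refer to these three blocks. To a state and a time we attach
\[
\bar p=p(r,\Theta),\qquad W=\nabla\Delta^{-1}q(r,\Theta),\qquad v=V+W,\qquad\bv=(v,\Theta,b).
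\]
Thus $V$ is the effective velocity of $v$. Let $\bA(\Theta)$ be the symmetric tensor with quadratic form
\[
\bA(\Theta)\nabla\by:\nabla\by=\bS(\Theta,\nabla y_1):\nabla y_1+\kappa(\Theta)|\nabla y_2|^2+\nu(\Theta)\big(|\curl y_3|^2+|\div y_3|^2\big).
\]
By Korn's inequality for the trace-free symmetric gradient, the integral of this form dominates $c\|\nabla\by\|_2^2$. Define
\begin{gather*}
\Sigma=\bA(\Theta)\nabla\bv-(\bar p\,{\rm Id},0,0),\qquad\bF=\div\Sigma+f,\\
f_1=\curl b\times b,\qquad f_3=b\cdot\nabla v-b\div v,\\
f_2=\bS(\Theta,\nabla v):\nabla v+\nu(\Theta)|\curl b|^2-\Theta p_\theta(r,\Theta)\div v.
\end{gather*}
Let $M$ be the diagonal matrix with blocks $r+N^{-1}$, $c_v(r,\Theta)$ and $1$. It is positive definite, so there is a unique $\bz\in\mathcal P_N^7$ with
\begin{equation}\label{z}
\Pi(M\bz)=\Pi\bF.
\end{equation}
We put
\begin{gather*}
X=\|\bV-\bar\bV\|_\infty+\int M\bz\cdot\bz,\qquad Z=1+\|\bz\|_{H^1},\qquad Z_*=1+\|\bz\|_5,\\
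\omega=1+r^2+|\nabla W|,\qquad\varpi=\omega+|\nabla\bV|.
\end{gather*}

\begin{lem}\label{static}
If $\delta$ is small, the density is $K$-tame and $X\le\delta$, then
\begin{gather}
\|\omega\|_{30}+\|\varpi\|_5+\|\bV\|_{W^{2,15/8}}+\|\bv\|_{W^{1,5}}+\|z_2\|_2\lesssim1,\label{s1}\\
\|\bV\|_{W^{2,4}}+\|\nabla\bV\|_\infty+\|(\div\Sigma,f,M\bz)\|_4\lesssim Z_*,\label{s2}\\
\|\bV\|_{H^2}+\|(\div\Sigma,f,M\bz)\|_2\lesssim1+\|r\|_\infty^{1/2},\label{s3}\\
\|\nabla\bV\|_\infty+\|\nabla^2\bV\|_3+\|\varpi\|_{30}\lesssim N^{3/5}.\label{s4}
\end{gather}
\end{lem}
\begin{proof}
The bound on $\omega$ follows from \eqref{tail} and the Calder\'on--Zygmund inequality. The bound on $z_2$ follows from $c_v\ge4a\Theta^3$. Since $W$ is a gradient, the terms containing $\nabla q$ cancel in
\[
\div\bS(\Theta,\nabla W)-\nabla\bar p=O(|\nabla\Theta|\,\omega).
\]
Let $\mathcal L=\div\bA(1)\nabla$, which is elliptic with constant coefficients. Then
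\[
|\div\Sigma-\mathcal L\bV|+|f|\lesssim\delta|\nabla^2\bV|+|\nabla\bV|^2+\omega^2.
\]
The Gagliardo--Nirenberg inequality gives $\|\nabla\bV\|_{2j}^2\lesssim\delta\|\nabla^2\bV\|_j$. By \eqref{z}, $\mathcal L\bV=\Pi(M\bz)-\Pi(\bF-\mathcal L\bV)$. For small $\delta$ we conclude that
\[
\|(\nabla^2\bV,\div\Sigma,f)\|_j\lesssim1+\|M\bz\|_j,\qquad j\in\{\tfrac{15}8,2,4\}.
\]
Since $|M|\lesssim1+r$, we have $\|M\bz\|_{15/8}\le\|M^{1/2}\|_{30}\|M^{1/2}\bz\|_2\lesssim1$. Likewise $\|M\bz\|_2\lesssim1+\|r\|_\infty^{1/2}$ and $\|M\bz\|_4\lesssim\|\bz\|_5$. The rest follows from Bernstein's inequality and the embeddings $W^{1,15/8}\subset L^5$ and $W^{1,4}\subset L^\infty$.
\end{proof}

The \emph{comparison system} is $\Pi D\bv=\bz$, where $D$ is still the material derivative along the weak velocity $u$. Equivalently,
\begin{equation}\label{ode}
\d_t\bV=\bz-\Pi\bG,\qquad\bG=u\cdot\nabla\bV+(DW,0,0).
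\end{equation}
Along its solutions,
\[
D\bv=\bz+\bg,\qquad\bg=(1-\Pi)\bG.
\]
The identity $\d_iDW=D\d_iW+\d_iu\cdot\nabla W$ determines the divergence and the curl of $DW$. It gives
\begin{equation}\label{DW}
\begin{gathered}
DW=\langle u\cdot\nabla W\rangle+\nabla\Delta^{-1}(Dq+\d_iu_j\d_jW_i)-\curl\Delta^{-1}(\nabla u_j\times\d_jW),\\
Dq=-q_\vr\,r\one_{\vr\le K}\div u+q_\theta\big(z_2+(1-\Pi)(u\cdot\nabla\Theta)\big),
\end{gathered}
\end{equation}
where $q$ and its derivatives are evaluated at $(r,\Theta)$.

Thus \eqref{ode} is an explicit ordinary differential system in finite dimension. Its right side is continuous in $\bV$, measurable in $t$, and bounded by $C_K(1+\|u\|_{H^1})$. By Carath\'eodory's theorem it has a solution, of class $H^1$ in time, as long as $\|\bV-\bar\bV\|_\infty<\delta$. Proposition \ref{chain} applies to $(r,\bv,\nabla\bv)$. Hence the Fourier coefficients of $M$, $\Sigma$ and $f$ are $H^1$ in time, and so is $\bz$. In particular $X$ is continuous. The field $v$ satisfies \eqref{test}.

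We measure the distance to the weak solution by
\begin{gather*}
w=u-v,\qquad k=B-b,\qquad\zeta=\theta/\Theta,\qquad\tau=\zeta^{3/2}-1+\log\zeta,\\
\bw=(w,\tau,k),\qquad R=\|\bw\|_{H^1}.
\end{gather*}
Note that $|\zeta-1|\le|\tau|$ and $|\nabla\zeta|\le|\nabla\tau|$.

\subsection{Second step: Bounds for the material derivative}
In this step and the next, $\bV$ solves \eqref{ode} on an interval where the density is $K$-tame and $X\le\delta$.

By \eqref{DW}, $\bG$ depends linearly on $(u,z_2)$. Write $\bG=\bG^v+\bG^w$ according to $(u,z_2)=(v,z_2)+(w,0)$. Since $r|q_\vr|+|q_\theta|\lesssim\omega$, Lemma \ref{static} gives
\begin{equation}\label{G}
\|\bG^v\|_{W^{1,4}}\lesssim Z_*,\qquad\|\bG^w\|_{W^{1,15/8}}\lesssim N^{3/5}R.
\end{equation}
Here we used $\frac1{30}+\frac15\le\frac14$ and $\frac1{30}+\frac12=\frac8{15}$. Proposition \ref{fourier}, and interpolation between $L^{15/8}$ and $L^5$ for the second part, then yield
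\begin{equation}\label{g}
\|\bg\|_5+\|D\bv\|_5\lesssim Z_*+N^{3/5}R,\qquad\|\bg\|_{9/4}\lesssim N^{-1}Z+N^{-2/15}R.
\end{equation}

\begin{lem}\label{hoff}
We have $\displaystyle\frac d{dt}\int M\bz\cdot\bz+cZ^2\le C+CN^{7/5}R^2$.
\end{lem}
\begin{proof}
Differentiating \eqref{z} and testing with $\bz$ gives
\[
\frac12\frac d{dt}\int M\bz\cdot\bz=\langle\d_t\bF,\bz\rangle-\frac12\langle(\d_tM)\bz,\bz\rangle.
\]
We apply $\langle\d_th,\varphi\rangle=\int(\varphi Dh+h\div(u\varphi))$ to $h=\Sigma,f,M$. In the term containing second derivatives of $\bz$ we integrate by parts:
\[
-\int\Sigma_{ij}u_l\d_j\d_l\bz_i=\int\div\Sigma\cdot(u\cdot\nabla\bz)+\int\Sigma_{ij}\d_ju_l\d_l\bz_i.
\]
Set $A_1=|\nabla\bg|+\varpi|\nabla u|+\varpi|D\bv|$ and $A_2=|\nabla\bz|+\varpi|\bz|$. We have $|\Sigma|\lesssim\varpi$ and $|f|\lesssim\varpi^2$. The chain rule, \eqref{th} and \eqref{ren} give
\[
|D\Sigma-\bA(\Theta)\nabla\bz|\lesssim A_1,\qquad|Df|\lesssim\varpi(|\nabla\bz|+A_1).
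\]
Consequently
\begin{align*}
\frac d{dt}\int M\bz\cdot\bz+c\|\nabla\bz\|_2^2&\lesssim\int\big(A_1A_2+\varpi|\bz||\nabla\bz|\big)+\int|(\div\Sigma,f,M\bz)||u||\nabla\bz|\\
&\quad+\int(1+r)\big(|\nabla u||M\bz||\bz|+|D\Theta||z_2|^2\big).
\end{align*}
By \eqref{G} and \eqref{s4}, $A_1$ is at most the sum of a function of size $Z_*$ in $L^2$ and one of size $N^{3/5}R$ in $L^{15/8}$. Also $\|A_2\|_2\lesssim Z$ and $\|A_2\|_{15/7}\lesssim N^{1/10}Z$. The first integral is therefore $O(Z_*Z+N^{7/10}RZ)$.

In the next two terms write $u=v+w$. The contributions of $v$ are $O(Z_*Z)$ by \eqref{s1} and \eqref{s2}. Those of $w$ are $O(K^{3/2}N^{1/2}RZ)$, by \eqref{s3} and $\|\nabla\bz\|_3+\|\bz\|_\infty\lesssim N^{1/2}Z$. The last term is at most $\|1+r\|_{60}\|D\Theta\|_5\|z_2\|_2\|z_2\|_5$, which is controlled by \eqref{g}.

The whole right side is thus $O(Z_*Z+N^{7/10}RZ)$. Proposition \ref{poinc} and $X\le\delta$ give $Z_*\le\alpha\|\nabla\bz\|_2+C_\alpha$. We take $\alpha$ small and use Young's inequality.
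\end{proof}

\subsection{Third step: The relative energy}
Let $\chi$ be a smooth, radial, compactly supported function equal to $1$ near the origin. Let $\chi_\ell$ be the Fourier multiplier with symbol $\chi(\cdot/\ell)$, and put $\Theta_\ell=\chi_\ell\Theta$. For small $\delta$ we have $\frac12\le\Theta_\ell\le2$. Moreover $\Theta_\ell=\Theta$ for $\ell\ge CN$. Define the excess energy and the excess pressure by
\begin{equation}\label{excess}
\cH=\int_K^\infty(\vr-\ell)_+\,p_\vr(\ell,\Theta_\ell)\frac{d\ell}\ell,\qquad\pi=\int_K^\infty\one_{\vr>\ell}\,p_\vr(\ell,\Theta_\ell)\,d\ell.
\end{equation}
By \eqref{th},
\begin{equation}\label{Hpi}
\vr^{5/3}\one_{\vr>2K}\lesssim\cH\lesssim\pi\approx(\vr-K)_+\vr^{2/3}.
\end{equation}
The relative energy of the state is
\[
Y=\int\Big(\tfrac12\vr|w|^2+\tfrac12|k|^2+\Phi(\vr,\theta|\Theta)+\cH\Big).
\]
By \eqref{Phi}, $\|\bw\|_{L^2(\T\setminus\cB)}^2\lesssim Y$.

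\begin{lem}\label{rel}
In integrated form between times of $\cG$,
\[
Y'+c\big(R^2+K^{5/3}\|\pi\|_1\big)\le CY+CN^{-2}Z^2.
\]
\end{lem}
\begin{proof}
\emph{The basic inequality.} Conservation of the total energy gives
\[
Y=E_0+\int\big(\tfrac12\vr|v|^2-\vr u\cdot v\big)+\int\big(\tfrac12|b|^2-B\cdot b\big)-\int\Theta\vr s-\int\big(\Psi(\vr,\Theta)-\cH\big).
\]
From the weak formulation,
\begin{align*}
\frac d{dt}\int\big(\tfrac12\vr|v|^2-\vr u\cdot v\big)&=\int\big(\bS(\theta,\nabla u):\nabla v-\vr w\cdot Dv-p\div v\big)-\int(\curl B\times B)\cdot v,\\
\frac d{dt}\int\big(\tfrac12|b|^2-B\cdot b\big)&=\int\big(\nu(\theta)\curl B\cdot\curl b-k\cdot\d_tb-(u\times B)\cdot\curl b\big),\\
-\frac d{dt}\int\Theta\vr s&\le\int\big(\theta^{-1}\kappa(\theta)\nabla\theta\cdot\nabla\Theta-\vr s\,D\Theta-\Theta\sigma\big).
\end{align*}
The three magnetic terms without $\nu$ add up to
\[
\int\big(k\cdot(\curl(v\times B)-\d_tb)+w\cdot(\curl b\times B)\big).
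\]
Expand the curl using $\div B=0$, substitute $B=b+k$, and integrate $k\cdot(v\cdot\nabla k)$ by parts. The sum becomes
\[
\int\big(k\cdot(f_3-Db)+w\cdot f_1\big)+O\Big(\int\varpi|\bw|^2\Big).
\]
Next, Taylor's formula gives
\[
\Psi(\vr,\Theta)-\cH=\Psi(r,\Theta)+(\vr-K)_+\Psi_\vr(K,\Theta)+\int_K^\infty(\vr-\ell)_+\big(p_\vr(\ell,\Theta)-p_\vr(\ell,\Theta_\ell)\big)\frac{d\ell}\ell.
\]
The integrand vanishes for large $\ell$. So \eqref{ren} and the chain rule apply, and
\[
-\frac d{dt}\int\big(\Psi(\vr,\Theta)-\cH\big)=\int\big((\bar p+\pi_1)\div u+(\vr s)(\vr,\Theta)D\Theta\big)+J,
\]
where
\begin{align*}
\pi_1&=p(\vr,\Theta)-\bar p-\pi=\int_K^\infty\one_{\vr>\ell}\big(p_\vr(\ell,\Theta)-p_\vr(\ell,\Theta_\ell)\big)d\ell,\\
J&=\int_K^\infty\!\!\int(\vr-\ell)_+\,p_{\vr\theta}(\ell,\Theta_\ell)\,D\Theta_\ell\,dx\,\frac{d\ell}\ell.
\end{align*}
Write $[h]=h(\vr,\theta)-h(\vr,\Theta)$ and $\mathbf d=(w,\zeta-1,k)$. We sum the four relations, and add and subtract $\int(\bF-M\bz)\cdot\mathbf d$. Since $\div b=-\div k$, the result is
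\begin{equation}\label{basic}
Y'+\int(\cD+\pi\div v)\le J_1+J_2+J_3+J+\int\pi_1\div w+C\int\varpi|\bw|^2,
\end{equation}
with
\begin{align*}
\cD&=\big(\zeta^{-1}\bS(\theta,\nabla u)-\bS(\Theta,\nabla v)\big):(\nabla u-\zeta\nabla v)\\
&\quad+\big(\zeta^{-1}\nu(\theta)\curl B-\nu(\Theta)\curl b\big)\cdot(\curl B-\zeta\curl b)+\nu(\Theta)|\div k|^2\\
&\quad+\big(\zeta^{-2}\kappa(\theta)\nabla\theta-\kappa(\Theta)\nabla\Theta\big)\cdot\nabla\zeta,\\
J_1&=\int(\bF-M\bz)\cdot\mathbf d,\qquad J_2=-\int\big(\vr w\cdot g_1+[\vr s]g_2+k\cdot g_3\big),\\
J_3&=\int\big((r+N^{-1}-\vr)w\cdot z_1-\mathfrak s\,z_2-\mathfrak p\div v\big).
\end{align*}
Here $\mathfrak s=[\vr s]-c_v(r,\Theta)(\zeta-1)$ and $\mathfrak p=[p]-p_\theta(r,\Theta)(\theta-\Theta)$.

\emph{The dissipation.} Put $A=\nabla w-(\zeta-1)\nabla v$. The first line of $\cD$ equals
\[
\zeta^{-1}\bS(\theta,A):A+\big(\bS(\theta,\nabla v)-\bS(\Theta,\nabla v)\big):A.
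\]
We have $\mu(\theta)/\zeta\gtrsim1$, and the second term is $O(\varpi|\zeta-1||A|)$. By Korn's inequality, the integral of this line is at least $c\|\nabla w\|_2^2-C\|\varpi\tau\|_2^2$. The second line is treated in the same way. The third line equals
\[
\Theta\kappa(\theta)|\nabla\log\zeta|^2+\big(\kappa(\theta)-\zeta\kappa(\Theta)\big)\nabla\Theta\cdot\nabla\log\zeta.
\]
It is at least $c|\nabla\tau|^2-C\varpi^2\tau^2$, because $|\kappa(\theta)-\zeta\kappa(\Theta)|^2\lesssim\kappa(\theta)\tau^2$. Therefore
\[
\int\cD-C\int\varpi|\bw|^2\ge c\|\nabla\bw\|_2^2-C\|\bw\|_5^2.
\]

\emph{The terms $J_1,J_2,J_3$.} By \eqref{z}, we may replace $\mathbf d$ by $(1-\Pi)\mathbf d$ in $J_1$. Hence $|J_1|\lesssim N^{-1}ZR$.

Use \eqref{th}, with Taylor's formula when $\frac12\le\zeta\le2$ and the growth bounds otherwise. This gives
\begin{gather*}
|[\vr s]|\lesssim(1+r+\theta^{3/2}+\vr^\sharp)|\tau|,\\
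|\mathfrak s|\lesssim(1+r)\tau^2+\vr^\sharp|\tau|,\qquad|\mathfrak p|\lesssim(1+r+\theta)\tau^2+\vr^\sharp|\tau|.
\end{gather*}
H\"older's inequality, \eqref{tail}, \eqref{s1} and \eqref{g} now yield
\begin{align*}
|J_2|&\lesssim\big(\|1+r+\theta^{3/2}\|_{8/3}\|\bg\|_{9/4}+\|\vr^\sharp\|_{5/3}\|\bg\|_5\big)\|\bw\|_6\lesssim N^{-1}ZR+N^{-2/15}R^2,\\
|J_3|&\lesssim\|N^{-1}+\vr^\sharp\|_{5/3}\|\bw\|_6\|(\bz,\varpi)\|_5+\big(\|1+r\|_{60}\|z_2\|_2+\|1+r+\theta\|_4\|\varpi\|_5\big)\|\tau\|_5^2\\
&\lesssim N^{-1}ZR+\|\bw\|_5^2.
\end{align*}

\emph{The high densities.} Since $W^{1,5}\subset C^{2/5}$, we have $|\Theta-\Theta_\ell|\lesssim\ell^{-2/5}$. As $p_{\vr\theta}$ is bounded,
\[
\pi_1^2\lesssim(\vr^{3/5}-K^{3/5})_+^2\lesssim\pi,\qquad\text{and so}\qquad\Big|\int\pi_1\div w\Big|\lesssim R\|\pi\|_1^{1/2}.
\]
For $J$, write
\[
D\Theta_\ell=\big\{\chi_\ell(z_2-\Pi(v\cdot\nabla\Theta))+v\cdot\nabla\Theta_\ell\big\}+\big\{w\cdot\nabla\Theta_\ell-\chi_\ell\Pi(w\cdot\nabla\Theta)\big\}.
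\]
The first bracket is $O(\ell^{3/5}Z)$ in $L^\infty$, by Bernstein's inequality from $L^5$. The second is $O(R)$ in $L^{30/11}$. Moreover $\int_K^\infty(\vr-\ell)_+\ell^{-2/5}d\ell\lesssim\pi$, and \eqref{tail} gives $\|(\vr-\ell)_+\|_{30/19}\le\ell^{-1/18}N^{-1}$ for $\ell\ge K$. Hence
\[
|J|\lesssim Z\|\pi\|_1+N^{-1}R.
\]
On $\{\vr>K\}$ we have, by \eqref{s2},
\[
\div v=q(K,\Theta)-\langle q(r,\Theta)\rangle+\div V\ge cK^{5/3}-CZ.
\]
Tameness gives $\|\pi\|_1\lesssim K^{5/3}N^{-2}$. Therefore, for any $\alpha>0$,
\[
Z\|\pi\|_1\le\alpha K^{5/3}\|\pi\|_1+C_\alpha N^{-2}Z^2.
\]

Insert these estimates in \eqref{basic}. Proposition \ref{poinc} gives $\|\bw\|_5\le\alpha\|\nabla\bw\|_2+C_\alpha Y^{1/2}$. The lemma follows from Young's inequality when $\alpha$ is small and $K$ is large.
\end{proof}

\subsection{Fourth step: Doubling the height}
In this step a prime denotes a quantity of height $2K$. In particular $N'=2^{40}N$.

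\begin{prop}\label{step}
Let $T$ and $\varepsilon_0$ be small and $K$ large. Let $t_0\in\cG$ with $0<t_0<T-1/K$, and suppose that the density is $K$-tame on $\cG\cap[t_0,T]$. Suppose that some state satisfies $X\le\delta/2$ and $Y\le N^{-2}$ at time $t_0$. Then:
\begin{enumerate}
\item System \eqref{ode} has a solution on $[t_0,T]$ issued from this state, with $X\le3\delta/4$ and
\begin{equation}\label{unif}
\sup_{\cG\cap[t_0,T]}Y+\int_{t_0}^T\big(R^2+K^{5/3}\|\pi\|_1+N^{-2}Z^2\big)dt\le CN^{-2}.
\end{equation}
\item The density is $2K$-tame on $\cG\cap[t_0,T]$.
\item At some time $t_1\in\cG\cap(t_0,t_0+1/K)$ there is a state of height $2K$ with
\[
X'\le X(t_0)+CK^{-1/14},\qquad Y'\le(N')^{-2}.
\]
\end{enumerate}
\end{prop}
\begin{proof}
(1) As long as $X\le\delta$, Lemma \ref{rel} and Gronwall's inequality give
\[
Y(t)+\int_{t_0}^t\big(R^2+K^{5/3}\|\pi\|_1\big)\lesssim N^{-2}\Big(1+\int_{t_0}^tZ^2\Big).
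\]
Insert this in Lemma \ref{hoff}. The term $CN^{-3/5}\int Z^2$ is absorbed, and
\[
\Big[\int M\bz\cdot\bz\Big]_{t_0}^t+c\int_{t_0}^tZ^2\le C(t-t_0)+CN^{-3/5}.
\]
This proves \eqref{unif} up to time $t$. By \eqref{G}, $\d_t\bV$ is then bounded in $L^2(L^2)$. The inequality $\|h\|_\infty\lesssim\|h\|_2^{1/7}\|h\|_{W^{1,4}}^{6/7}$ and \eqref{s1} give $\|\bV(t)-\bV(t_0)\|_\infty\lesssim(t-t_0)^{1/14}$. Hence
\begin{equation}\label{Xinc}
X(t)\le X(t_0)+C(t-t_0)^{1/14}+CN^{-3/5}\le3\delta/4.
\end{equation}
By continuity the solution extends to $[t_0,T]$.

(2) By \eqref{Hpi} and \eqref{unif}, $\int_{\vr>2K}\vr^{5/3}\le CK^{-80}\le(2K)^{5/3-80}$ for large $K$.

(3) By \eqref{unif}, we can choose $t_1$ such that
\begin{equation}\label{good}
R^2+K^{5/3}\|\pi\|_1\lesssim KN^{-2},\qquad Z^2\lesssim K.
\end{equation}
We work at this time, and put $\epsilon=K^2N^{-1}$. A first guess for the new state is
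\[
\tilde\bV=\Pi'(u-\tilde W,\theta,B),\qquad\tilde W=\nabla\Delta^{-1}q(r',\Pi'\theta).
\]
We have $\|\theta-\Theta\|_{H^1}\lesssim R$, so $\Pi'\theta$ is uniformly close to $\Theta$ by Bernstein's inequality. For $\Theta'\in[\frac12,2]$,
\begin{equation}\label{qlip}
|(p,q)(r',\Theta')-(p,q)(r,\Theta)|\lesssim K^{5/3}\one_{\vr>K}+\omega|\Theta'-\Theta|.
\end{equation}
With \eqref{tail} this gives $\|\tilde W-W\|_{H^1}\lesssim\epsilon$. Setting $\mathbf h=(u-\tilde W,\theta,B)-\tilde\bV$, we obtain
\[
\|\tilde\bV-\bV\|_{H^1}+\|\mathbf h\|_{H^1}+N\|\mathbf h\|_2\lesssim\epsilon.
\]

We now look for $\bV'=\tilde\bV+\by$ such that $\bz'=\bz+N\by$. This means finding a zero of
\[
\mathcal N(\by)=\Pi'\big(M'(\bz+N\by)-\bF'\big),
\]
where $M'$ and $\bF'$ are attached to $\bV'$. Let $\by$ range over the ball $\|\by\|_{H^1}\le K\epsilon$ of $\mathcal P_{N'}^7$. There
\begin{equation}\label{close}
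\|\bV'-\bV\|_{W^{1,5}}\lesssim N^{9/10}K\epsilon=K^{-1}.
\end{equation}
So $\bV'$ is a state, and $\|\varpi'\|_5\lesssim1$ by \eqref{tail}. From \eqref{qlip} and \eqref{s1},
\[
\|W'-W\|_{H^1}+\|\Sigma'-\Sigma-\bA(\Theta')\nabla\by\|_2\lesssim\epsilon+\|\by\|_5.
\]
We also have the pointwise bounds
\begin{gather*}
|f'-f|\lesssim(\varpi+\varpi')\big(|\nabla(\bv'-\bv)|+|r'-r|\big)+(\varpi+\varpi')^2|\bV'-\bV|,\\
|(M'-M)\bz|\lesssim(N^{-1}+K\one_{\vr>K})|\bz|+\omega|\Theta'-\Theta||z_2|.
\end{gather*}
They give $\|f'-f\|_{5/4}+\|(M'-M)\bz\|_{5/4}\lesssim\epsilon+\|\by\|_{H^1}$. Finally $\|M\bz-\bF\|_{H^{-1}}\lesssim N^{-1}Z\lesssim\epsilon$ by \eqref{z}. Altogether,
\begin{align*}
\int\mathcal N(\by)\cdot\by&\ge N\int M'\by\cdot\by+c\|\nabla\by\|_2^2-C(\epsilon+\|\by\|_5)\|\by\|_{H^1}\\
&\ge\frac N2\int M'\by\cdot\by+c\|\by\|_{H^1}^2-C\epsilon^2,
\end{align*}
where the second line uses Proposition \ref{poinc}. This is positive on the boundary of the ball. By Brouwer's theorem $\mathcal N$ has a zero, and this zero satisfies
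\begin{equation}\label{y}
N\int M'\by\cdot\by+\|\by\|_{H^1}^2\lesssim\epsilon^2.
\end{equation}
Thus $\|(M')^{1/2}(\bz'-\bz)\|_2\lesssim N^{1/2}\epsilon$ and $|\int(M'-M)\bz\cdot\bz|\lesssim\epsilon Z$. Together with \eqref{close} and \eqref{Xinc}, this proves the bound on $X'$.

It remains to estimate $Y'$. We have
\[
(u,\theta,B)-\bv'=\mathbf h-\by-(W'-\tilde W,0,0),
\]
and $\|W'-\tilde W\|_{H^1}\lesssim K^{5/3}\|y_2\|_2\lesssim K^{5/3}N^{-1/2}\epsilon$. Using $\vr\le r'+\vr^\sharp$, \eqref{tail} and \eqref{y}, we get
\[
\int\big(\vr|w'|^2+|k'|^2+(1+\vr)|\theta-\Theta'|^2\big)\lesssim K^5N^{-1}\epsilon^2,\qquad\|\theta-\Theta'\|_4^4\lesssim\epsilon^4.
\]
On $\{\theta<\frac14\}$ we have $|\log\theta|\lesssim|\tau|^{12/5}$. The last term of \eqref{Phi} therefore contributes at most $C\|\vr\|_{5/3}\|\tau\|_6^{12/5}\lesssim\epsilon^{12/5}$. By \eqref{Hpi} and \eqref{good}, $\int\cH'\lesssim\|\pi\|_1\lesssim K^{-2/3}N^{-2}$. Since $N=K^{40}$, all these terms are $O(K^{-2/3}N^{-2})$. So $Y'\le2^{-80}N^{-2}$ for large $K$.
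\end{proof}

\subsection{Last step: Passing to the limit}
Fix $T$ small, then $K_0$ large, and let $K_n=2^nK_0$. Choose $t_0\in\cG\cap(0,T/4)$, and consider the constant state $\bar\bV$ at height $K_0$. For this state $\div\Sigma=0$. As $\varepsilon_0\to0$, the field $W$ tends to zero in every $W^{1,j}$ with $j<\infty$, uniformly over all solutions with $\cE\le\varepsilon_0$. Hence $X$ and $Y$ tend to zero. Also $\int_{\vr>2}\vr^{5/3}\lesssim\varepsilon_0$. So for small $\varepsilon_0$ the hypotheses of Proposition \ref{step} hold, with $X\le\delta/4$.

We may suppose that $\sum K_n^{-1}\le T/4$ and $C\sum K_n^{-1/14}\le\delta/4$. The proposition can then be iterated indefinitely. On $[T/2,T]$ we obtain solutions $\bV_n$ of every height $K_n$ that satisfy \eqref{unif} and Lemma \ref{static}.

By \eqref{unif}, $\bv_n\to(u,\theta,B)$ in $L^2(H^1)$. By \eqref{tail}, $\vr\in L^\infty(L^{60})$ and $q(r_n,\Theta_n)\to q(\vr,\theta)$ in $L^2(L^2)$. Thus $V_n\to\ue$. By \eqref{g}, $\bg_n\to0$ in $L^2(L^2)$. Hence $\bz_n$ converges weakly to $D(u,\theta,B)$ in $L^2(H^1)$. By lower semicontinuity, $|\theta-1|\le\delta$, and we have bounds for
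\begin{gather*}
(\ue,\theta,B)\in L^2(W^{2,4}),\qquad D(u,\theta,B)\in L^2(H^1),\\
(\sqrt\vr Du,D\theta,DB)\in L^\infty(L^2).
\end{gather*}

We next bound the density. For a positive absolutely continuous function $\ell(t)$, Proposition \ref{chain} and an approximation of the positive part give
\begin{equation}\label{barrier}
\frac d{dt}\int(\vr-\ell)_+=-\int_{\vr>\ell}\Big(\frac{d\ell}{dt}+\ell\div u\Big).
\end{equation}
Here $\div u=q-\langle q\rangle+\div\ue\ge c\vr^{5/3}-\psi(t)$, where $\psi=C+\|\div\ue\|_\infty$ is bounded in $L^1(T/2,T)$. Take
\[
\ell(t)=L\,(t-T/2)^{-3/5}\exp\int_{T/2}^t\psi,\qquad cL^{5/3}\ge\tfrac35.
\]
The right side of \eqref{barrier} is then nonpositive, and $\int(\vr-\ell)_+\lesssim\ell^{-2/3}\to0$ as $t\downarrow T/2$. Hence $\vr\le\ell(t)$, and $\vr\le C$ on $(3T/4,T)$. On that interval \eqref{s3} bounds $(\ue,\theta,B)$ in $L^\infty(H^2)$. It follows that $u$ is bounded in $L^\infty(W^{1,6})$. This proves \eqref{reg}.

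Finally, let $\varsigma\ge0$ be the left side of the entropy balance minus $\sigma$. The chain rule now gives
\begin{align*}
\d_t(\vr s)+\div(\vr su)&=\theta^{-1}c_vD\theta+p_\theta\div u,\\
\d_t(\vr e)+\div(\vr eu)&=c_vD\theta+(\theta p_\theta-p)\div u.
\end{align*}
So $\varsigma$ is an integrable function, and
\[
\theta\varsigma=\d_t(\vr e)+\div(\vr eu-\kappa\nabla\theta)+p\div u-\bS:\nabla u-\nu|\curl B|^2.
\]
Since $\vr,u,B$ are bounded and $\d_t(u,B)\in L^2(L^2)$, we may test the momentum and induction equations with $u$ and $B$. Adding the results shows that $\int\theta\varsigma$ is the time derivative of the total energy, which is zero. Hence $\varsigma=0$, and Theorem \ref{eps} is proved. \qed

\section{The proof of time-decay estimates}
\subsection{The proof of Theorem \ref{main}}
No smallness is assumed here, and constants may depend on $\cE_0$. Put $\cD_0=\int\sigma$ and $\cQ=\int Q(\vr)$. The entropy inequality gives $\cE'+\cD_0\le0$ in distributions. By Korn's and Poincar\'e's inequalities and the conditions $\int\vr=1$, $\int\vr u=0$,
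\[
\|(u,B-I)\|_{H^1}^2+\|(\nabla\theta,\nabla\log\theta)\|_2^2\lesssim\cD_0.
\]

We first recover dissipation for the density. Let $h=\min(\vr,2)$, $\phi=\nabla\Delta^{-1}h$ and $\mathcal I=\int\vr u\cdot\phi$. Then $\|\phi\|_{H^1}\lesssim\cQ^{1/2}$ and $\|\phi\|_{W^{1,15}}\lesssim1$. By \eqref{ren}, $\|\d_t\phi\|_6\lesssim\cD_0^{1/2}$. Also $|\mathcal I|\le\|\sqrt\vr u\|_2\|\sqrt\vr\|_3\|\phi\|_6\lesssim\cE$. The momentum equation gives
\[
\mathcal I'=\int p\,(h-\langle h\rangle)+\int\big(\vr u\cdot\d_t\phi+(\vr u\otimes u-\bS):\nabla\phi+(\curl B\times B)\cdot\phi\big).
\]
Let $\vartheta=\langle\theta\rangle\lesssim1$. Use $|\bS|\lesssim(1+|\theta-\vartheta|)|\nabla u|$ and $B=I+(B-I)$. H\"older's inequality then bounds the second integral by $C(\cD_0+\cD_0^{1/2}\cQ^{1/2})$. Next,
\begin{equation}\label{plip}
|(p,\vr e)(\vr,\theta)-(p,\vr e)(\vr,\vartheta)|\lesssim(1+\vr)|\theta-\vartheta|+|\theta-\vartheta|^4.
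\end{equation}
We have $\|(1+\vr)(h-\langle h\rangle)\|_{6/5}\lesssim\cQ^{1/2}$ and $\|\theta-\vartheta\|_4^4\lesssim\cD_0$. So replacing $p$ by $p(\vr,\vartheta)$ causes an error of the same size.

By \eqref{th}, $p(\vr,\vartheta)-c\vr^{5/3}$ is nondecreasing in $\vr$. Its covariance with $h$ is therefore nonnegative. Since $\langle h\rangle\le1\le\langle\vr^{5/3}\rangle$,
\[
\int p(\vr,\vartheta)(h-\langle h\rangle)\ge c\int(\vr^{5/3}-1)(h-\langle h\rangle)\ge c\int(\vr^{5/3}-1)(h-1)\gtrsim\cQ.
\]
We have shown that
\begin{equation}\label{I}
\mathcal I'\ge c\cQ-C\cD_0.
\end{equation}

We claim that $\cE\lesssim\Xi\triangleq\cD_0+\cQ$. As $\cE\le\cE_0$, we may suppose that $\Xi$ is small. Conservation of energy, the choice $\bar\theta=1$, \eqref{th} and \eqref{plip} give
\[
e(1,1)-e(1,\vartheta)=\int\big(\tfrac12\vr|u|^2+\tfrac12|B-I|^2+\vr e-e(1,\vartheta)\big)=O(\Xi^{1/2}).
\]
The left side has modulus at least $a|1-\vartheta^4|\ge a|1-\vartheta|$. Hence $\|\theta-1\|_{H^1}^2\lesssim\Xi$. In particular the set $\{\theta<\frac12\}$ is small, and Proposition \ref{poinc} gives $\|\log\theta\|_{H^1}^2\lesssim\Xi$. The claim now follows from \eqref{Phi} and $\int\vr|f|^2\lesssim\|f\|_{H^1}^2$.

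For small $\alpha>0$, the functional $\cE-\alpha\mathcal I$ is equivalent to $\cE$. By \eqref{I} and the claim,
\[
(\cE-\alpha\mathcal I)'\le-c(\cD_0+\cQ)\le-c'(\cE-\alpha\mathcal I).
\]
This proves \eqref{exp}. Thus $\cE\le\varepsilon_0$ after a time that depends only on the stated quantities, and Theorem \ref{eps} completes the proof. \qed

\subsection{The proof of Corollary \ref{cor}}
For $t>T_*$, the bounds \eqref{reg} and $|\{\vr<\frac12\}|\lesssim\cE$ give
\[
\|(\vr-1,u,\ue,\theta-1,B-I)\|_2^2\lesssim\cE\lesssim e^{-ct}.
\]
Interpolation with \eqref{reg} shows that $\|\vr-1\|_4$ and $\|(\ue,\theta-1,B-I)\|_{W^{1,4}}$ decay exponentially. By the definition of $\ue$, so does $\|u\|_{W^{1,4}}$.

Put $\psi=\|\div\ue\|_\infty+\|q(1,\theta)-\langle q(\vr,\theta)\rangle\|_\infty$. Interpolation between $L^2$ and $W^{2,4}$ gives $\int_t^{t+1}\psi\lesssim e^{-ct}$. On $\{\vr>1\}$ we have $\div u\ge c_1\log\vr-\psi$ for some $c_1>0$. Let $y$ solve $y'+c_1y=\psi$, with $y(T_*)>0$ so large that $\vr(T_*)\le e^{y(T_*)}$. Then \eqref{barrier} with $\ell=e^y$ gives $\vr\le e^{y(t)}$ for $t\ge T_*$. Since $y$ decays exponentially, the proof is complete. \qed

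\end{document}
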